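\documentclass[final]{siamltex}

\usepackage{algorithm}
\usepackage{algorithmic}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\numberwithin{algorithm}{section}
\newtheorem{thm}{{\sc Theorem}}[section]
\newtheorem{lem}[thm]{{\sc Lemma}}
\newtheorem{cor}[thm]{{\sc Corollary}}
\newtheorem{rem}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\tr}{^{\sf T}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\title{Memory Lower Bounds for Quasi-Newton and Other Gradient Methods\\ on Smooth Strongly Convex Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Limited-memory quasi-Newton methods avoid storing a dense matrix. We prove that this saving must be paid for in gradient evaluations, already for infinitely differentiable, strongly convex functions with a polynomially bounded condition number $\kappa$. In dimension $n$, such functions can be minimized with $\tilde O(n)$ gradients and $\tilde O(n^2)$ bits of memory. First, we show that every deterministic method with $S$ bits needs $\tilde\Omega(n^2/\sqrt S)$ oracle calls, so nearly quadratic memory is necessary for the optimal number of calls. Second, we prove the bound $\tilde\Omega(n^{8/3}/S^{4/3})$ for randomized methods. Third, we show that nearly linear memory and nearly linearly many calls can be had together if and only if $\kappa=\tilde O(n^2)$. The lower bounds allow exact function values, gradients and Hessian-vector products. Trade-offs of this kind were known for nonsmooth functions, and Marsden, Sharan, Sidford and Valiant posed the smooth case as an open problem. Our main tool is a lower bound for finding null vectors of a positive semidefinite matrix from adaptive matrix-vector products and stored information.

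\vspace{0.5cm}

\noindent {\bf Keywords:} Quasi-Newton Method, Limited Memory, Smooth Convex Optimization, Oracle Complexity, Lower Bound, Matrix-Vector Product

\vspace{0.3cm}

\noindent {\bf Mathematics Subject Classification 2020:} 90C60; 90C53; 90C25; 68Q17
\end{abstract}

\section{Introduction}\label{sec:intro}

We study the problem
\be\label{prob}
\min_{x\in\R^n}\quad f(x),
\ee
where $f$ is smooth and is known only through an oracle for its derivatives. When the oracle is noisy, the basic method is the stochastic approximation scheme of Robbins and Monro \cite{rm51}, whose complexity for nonconvex $f$ was established by Ghadimi and Lan \cite{gl13}. Methods of this type store a few vectors, and their worst-case cost grows polynomially with the Lipschitz constant of $\nabla f$. The same is true with exact gradients. For strongly convex $f$ with condition number $\kappa$, the accelerated gradient method takes $\tilde O(\sqrt\kappa)$ iterations, and this is optimal as long as $\sqrt\kappa$ is small compared with $n$ \cite{ny83,n04}.

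Quasi-Newton methods try to overcome ill-conditioning by learning curvature. They iterate
\be\label{qn}
x_{i+1}=x_i-\alpha_iB_i^{-1}G_i,
\ee
where $G_i$ is an exact or sampled gradient and $B_i$ is built from earlier gradients. Wang, Ma and Liu \cite{wml14} gave a general framework of such methods for nonconvex stochastic problems, with two choices of $B_i$. One is a dense damped BFGS matrix. The other is a multiple of the identity in the style of Barzilai and Borwein \cite{bb88}, introduced to avoid the cost of a dense matrix. In their nonconvex experiments the dense update was the most accurate and also the most expensive. Limited-memory updates \cite{ln89,bhns16,wmgl17} lie between these extremes. It is natural to ask whether a sufficiently good compressed representation of curvature can do everything that a dense one does.

In terms of oracle calls, the benchmark is known. Cutting plane methods minimize a convex function with $\tilde O(n)$ gradients and $\tilde O(n^2)$ bits, and the condition number enters only through its logarithm. Woodworth and Srebro \cite{ws19} asked whether this much memory is needed. For {\it nonsmooth} convex functions, Marsden, Sharan, Sidford and Valiant \cite{mssv22} proved that randomized methods with $S$ bits need $\tilde\Omega(n^{8/3}/S^{4/3})$ calls. Blanchard, Zhang and Jaillet \cite{bzj23} proved the bound $\tilde\Omega(n^{5/3}/S^{1/3})$ for deterministic methods. Chen and Peng \cite{cp23} showed that randomized methods need nearly quadratic memory at quasi-polynomially small accuracy. See \cite{mns26} for stronger nonsmooth trade-offs and \cite{b24} for feasibility problems.

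These results do not cover the functions for which quasi-Newton methods are designed. The authors of \cite{mssv22} point out that standard smoothing techniques do not readily apply to their proof. They leave the smooth case open and name quasi-Newton methods as a motivation. Informally, the difficulty is the following. Their hard function contains a term $\|Ax\|_\infty$, and a subgradient reveals only one row of $A$. Once the maximum is smoothed, a method can store a single point at which all rows are active. Gradients near that point give products with a matrix such as $A\tr A$, and a few such products suffice to project a vector onto the null space of $A$.

We deal with this by granting matrix-vector products from the start and making them insufficient. This calls for a matrix with a {\it large} null space that is nevertheless hard to reach with almost $n$ products, even with the help of stored information. The linear lower bound of Braverman, Hazan, Simchowitz and Woodworth \cite{bhsw20} concerns a square Wishart matrix, which has no such null space. The general reduction to block Krylov methods in \cite{cdlln23} requires $n$ to exceed the square of the number of products. Our contributions are as follows.
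\begin{itemize}
\item[1.] We construct a random positive semidefinite matrix with nullity at least $n/2$ for which $S$ stored bits and $cn/\log^2n$ adaptive products yield only $\tilde O(1+S/n)$ independent approximate null vectors. This follows from the tail bound in Theorem \ref{thm:matvec}.
\item[2.] For $C^\infty$ strongly convex functions, we prove that deterministic and randomized methods with $S\ge n$ bits need, respectively,
\[
\tilde\Omega\Big(\frac{n^2}{S}\min\Big\{S^{1/2},\Big(\frac{\kappa}{n^2}\Big)^{1/5}\Big\}\Big)
\quad\mbox{and}\quad
\tilde\Omega\Big(\frac{n^2}{S}\min\Big\{\Big(\frac{n^2}{S}\Big)^{1/3},\Big(\frac{\kappa}{n^2}\Big)^{1/5}\Big\}\Big)
\]
oracle calls whenever these quantities exceed $n$ (Theorems \ref{thm:det} and \ref{thm:rand}). To our knowledge, these are the first superlinear lower bounds for memory-limited methods with an exact oracle on smooth convex functions of polynomial condition number.
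\item[3.] We deduce two statements that are sharp up to logarithmic factors. Deterministic methods need $n^2$ bits to attain the optimal number of calls, and methods with linear memory attain it precisely when $\kappa$ is at most $n^2$ (Corollaries \ref{cor:quad} and \ref{cor:threshold}).
\end{itemize}

The overall plan of the proof comes from \cite{mssv22}: hide a Nemirovski function \cite{n94} behind a barrier, force independent queries near a null space, and cut the run into windows. Choosing the Nemirovski vectors adaptively against a deterministic method is classical, and was combined with memory arguments in \cite{bzj23}. Local smoothing of a maximum is used in \cite{gn15}. The new ingredient is Section \ref{sec:matvec}.

{\bf Notation.} We write $\|\cdot\|$ for the Euclidean and spectral norms, and $P_Z$ for the orthogonal projection onto a subspace $Z$. The singular values of $B$ are $\sigma_1(B)\ge\sigma_2(B)\ge\cdots$, and
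\[
\pi_j(B)=\sigma_1(B)\cdots\sigma_j(B),\qquad \pi_0(B)=1,\qquad \Pi(B)=\max_{j\ge0}\pi_j(B).
\]
We use the standard inequality $\pi_j(BC)\le\pi_j(B)\pi_j(C)$ \cite{hj91}. If $B$ has $s$ columns, we call $\pi_s(B)$ their {\it volume}. It is the product of the distances from each column to the span of the preceding ones. A {\it Gaussian matrix} has independent $N(0,1)$ entries. Throughout, $n$ exceeds a sufficiently large absolute constant. The symbols $O$, $o$ and $\asymp$ are uniform in all other parameters, and $\tilde O$, $\tilde\Omega$ hide powers of $\log(n\kappa)$.

{\bf Organization.} Section \ref{sec:model} defines the class of methods. Section \ref{sec:matvec} proves the lower bound for matrix-vector products, and Section \ref{sec:hard} builds smooth convex functions from it. Section \ref{sec:main} contains the main theorems and their consequences. Section \ref{sec:concl} lists what remains open.

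\section{A general framework for limited-memory methods}\label{sec:model}

We use the memory model of \cite{ws19,mssv22}, with a stronger oracle.
\begin{itemize}
\item[{\bf AS.1}]\quad $f$ belongs to the class $\F(n,\kappa)$ of $C^\infty$ functions on $\R^n$ that satisfy $I\preceq\nabla^2f(x)\preceq\kappa I$ for all $x$ and have a minimizer of norm at most $3$.
\item[{\bf AS.2}]\quad A call to the oracle at a pair $(x,w)\in\R^n\times\R^n$ returns $f(x)$, $\nabla f(x)$ and $\nabla^2f(x)w$ exactly.
\item[{\bf AS.3}]\quad Between two calls, the method retains only a state of $S$ bits and the iteration number.
\end{itemize}

\begin{algorithm}[ht]
\caption{{\bf A general method with $S$ bits of memory}}\label{alg}
\begin{algorithmic}[1]
\REQUIRE {An initial state $z_1\in\{0,1\}^S$ and arbitrary Borel maps $\phi_i,\psi_i$ for $i\ge1$.}
\FOR {$i=1,2,\ldots$}
\STATE Choose $(x_i,w_i)=\phi_i(z_i)$ and call the oracle.
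\STATE Set $z_{i+1}=\psi_i\big(z_i,f(x_i),\nabla f(x_i),\nabla^2f(x_i)w_i\big)\in\{0,1\}^S$.
\ENDFOR
\end{algorithmic}
\end{algorithm}

The maps in Algorithm \ref{alg} may use unlimited time, precision and workspace. In a {\it randomized} method, the initial state and the maps also depend on a random seed, which is not charged to the memory.

We call $x$ a {\it solution} if $f(x)\le\min f+1$. The method {\it solves $f$ in $T$ calls} if one of $x_1,\ldots,x_T$ is a solution. A method with a separate output point can query it with one more call. By strong convexity, every $x$ with $\|\nabla f(x)\|\le1$ is a solution, so our lower bounds also apply to finding approximate stationary points.

\begin{rem}\label{rem:upper}
Two upper bounds serve as benchmarks. The center of gravity method with rounded gradients solves every $f\in\F(n,\kappa)$ with $\tilde O(n)$ calls and $\tilde O(n^2)$ bits \cite{ws19}. The accelerated gradient method does so with $\tilde O(\sqrt\kappa)$ calls and $\tilde O(n)$ bits. Indeed, its Lyapunov function contracts by the factor $1-\kappa^{-1/2}$ in each step \cite{n04}, and rounding its two stored vectors to $O(\log(n\kappa))$ bits per coordinate changes that function by a polynomially small amount.
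\end{rem}

\section{A lower bound for matrix-vector products}\label{sec:matvec}

Set
\[
D=\lceil(1152\log n)^2\rceil,\qquad b=\lfloor n/(2D)\rfloor,\qquad m=Db\le n/2,\qquad \lambda_l=n^{-2(l-1)/D}.
\]
Thus $b\asymp n/\log^2n$. Let $A$ be an $m\times n$ Gaussian matrix, divided into blocks $A_1,\ldots,A_D$ of $b$ rows each, and define
\be\label{H}
\Lambda={\rm diag}(\lambda_1I_b,\ldots,\lambda_DI_b),\qquad H=A\tr\Lambda A.
\ee
The matrices $H$ and $A$ have the same null space, and $\|Ax\|^2\le n^2x\tr Hx$ for all $x$. We will use the following fact \cite{ds01}. For a $p\times p'$ Gaussian matrix $G$ with $p\ge p'$ and for $u\ge0$, each of the events
\be\label{ds}
\sigma_1(G)>\sqrt p+\sqrt{p'}+u,\qquad \sigma_{p'}(G)<\sqrt p-\sqrt{p'}-u
\ee
has probability at most $e^{-u^2/2}$.

A {\it strategy} chooses $x_1,\ldots,x_t$ deterministically and adaptively, and receives $Hx_i$ after choosing $x_i$. By Gram--Schmidt, it can be simulated by a strategy with $t$ orthonormal queries whose span contains the original ones. The first lemma describes all such strategies through a single nilpotent matrix. It uses the conditioning technique of Bolthausen \cite{b14}.

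\begin{lem}\label{lem:rep}
Let $X=[x_1,\ldots,x_t]$ be the orthonormal queries of a strategy. On an extension of the probability space there are $b\times t$ Gaussian matrices $G_1,\ldots,G_D$ and a strictly upper triangular $t\times t$ matrix $N$ such that
\be\label{rep}
A_lX=G_l(I-\lambda_lN)^{-1},\qquad l=1,\ldots,D.
\ee
\end{lem}

\begin{proof}
At step $i$, reveal $y_i=Ax_i$ and then $A\tr\Lambda y_i=Hx_i$. Let $X_i={\rm span}\{x_j:j<i\}$ and $Z_i={\rm span}\{\Lambda y_j:j<i\}$. Everything revealed before step $i$ consists of adaptively chosen linear measurements of $A$. In the Frobenius inner product, the orthogonal complement of these measurements is the space of matrices $P_{Z_i^\perp}BP_{X_i^\perp}$. By induction on the measurements, the component of $A$ in this space is conditionally standard Gaussian on it. Since $x_i$ is a unit vector orthogonal to $X_i$, the conditional law of $P_{Z_i^\perp}y_i$ is $N(0,P_{Z_i^\perp})$.

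Draw an independent $\tilde g_i\sim N(0,I_m)$ and put $g_i=P_{Z_i^\perp}y_i+P_{Z_i}\tilde g_i$. Given the past, $g_i\sim N(0,I_m)$. Hence $G=[g_1,\ldots,g_t]$ is a Gaussian matrix. Moreover, $y_i-g_i\in Z_i$ for every $i$. This means that $AX=G+\Lambda AXN$ for a strictly upper triangular $N$. The $l$-th block of rows of this identity is $A_lX(I-\lambda_lN)=G_l$.
\end{proof}

The matrix $N$ depends on the $G_l$ in an arbitrary way, so we need a property of the $G_l$ alone. It must fail with such small probability that we can later take a union bound over all memory states. Write $G^+=(G\tr G)^{-1}G\tr$.

\begin{lem}\label{lem:gauss}
Let $G$ be a $b\times t$ Gaussian matrix with $t\le b/4$, and let $k\ge1$ be an integer. With probability at least $1-e^{-kb/128}$,
\be\label{good}
\Pi\big(\sqrt b\,G^+/8\big)\le n^k.
\ee
\end{lem}

\begin{proof}
By \eqref{ds}, the set of matrices with $\sigma_t\ge\sqrt b/4$ has Gaussian measure at least $1/2$. If $G$ has $k$ singular values below $\sqrt b/8$, then its Frobenius distance from this set is at least $\sqrt{kb}/8$, by Mirsky's inequality $\sum_i(\sigma_i(B)-\sigma_i(C))^2\le\|B-C\|_F^2$. By the Gaussian isoperimetric inequality, this has probability at most $\frac12e^{-kb/128}$. Outside this event, the maximum that defines the left side of \eqref{good} is attained at some $j<k$.

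For $J\subseteq\{1,\ldots,t\}$, let $d_J$ be the corresponding principal minor of $(b/64)(G\tr G)^{-1}$. Then
\[
\pi_j\big(\sqrt b\,G^+/8\big)^2\le\sum_{|J|=j}d_J.
\]
By Jacobi's identity for complementary minors, $(b/64)^{|J|}/d_J$ is the product of the squared distances from the columns in $J$, taken in turn, to the span of the columns outside $J$ and the earlier columns in $J$. These are independent $\chi^2$ variables with at least $3b/4$ degrees of freedom. For $p=\lfloor b/4\rfloor$ and $\nu\ge3b/4$ we have
\[
\E\big[(\chi^2_\nu)^{-p}\big]=\prod_{i=1}^p(\nu-2i)^{-1}\le(b/4)^{-p}.
\]
Hence $\E[d_J^p]\le1$, and $d_J>n^k$ has probability at most $n^{-kp}$. There are at most $n^k$ nonempty sets $J$ with $|J|\le k$. So all their minors are at most $n^k$, except with probability $n^{k(1-p)}\le\frac12e^{-kb/128}$. This gives \eqref{good}.
\end{proof}

Identity \eqref{rep} controls $(I-\lambda N)^{-1}$ at only $D$ values of $\lambda$. The next lemma extends the control to the intervals between them. It allows a few very large singular values, which will account for the stored information.

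\begin{lem}\label{lem:res}
Let $N$ be a nilpotent $t\times t$ matrix and $R(\lambda)=(I-\lambda N)^{-1}$. Suppose that $\lambda_0>0$, $\beta\ge1$ and $\Pi(R(\lambda_0)/\beta)\le\Theta$. Then for every $t\times s$ matrix $W$ with $s\le t$ and every $\lambda$ with $|\lambda/\lambda_0-1|\le1/(12\beta)$,
\[
\pi_s(R(\lambda)W)\le2^s\,\Theta^6\,\pi_s(R(\lambda_0)W).
\]
\end{lem}

\begin{proof}
Write $R=R(\lambda_0)$, and for complex $\zeta$ put $M(\zeta)=(1+\zeta)I-\zeta R$. Then
\[
I-(1+\zeta)\lambda_0N=(I-\lambda_0N)M(\zeta).
\]
Therefore $\det M(\zeta)=1$ and $R((1+\zeta)\lambda_0)=M(\zeta)^{-1}R$. It suffices to show that $\pi_s(M(\zeta)^{-1})\le2^s\Theta^6$ for $|\zeta|\le1/(12\beta)$.

Split the singular value decomposition as $R=R'+R''$, where $\|R'\|\le2\beta$ and $R''$ carries the singular values above $2\beta$. Since $1+\sigma\le\sigma^2$ for $\sigma\ge2$,
\[
\prod_i\big(1+\sigma_i(R'')/\beta\big)\le\Theta^2.
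\]
For $|\zeta|\le1/(6\beta)$, the matrix $M_0=(1+\zeta)I-\zeta R'$ satisfies $\|M_0-I\|\le1/2$, so $\|M_0^{-1}\|\le2$. We have $M=M_0(I-E)$ with $E=\zeta M_0^{-1}R''$, and $\sigma_i(I-E)\le1+\sigma_i(E)\le1+\sigma_i(R'')/\beta$. Hence
\be\label{IE}
\pi_j(I-E)\le\Theta^2\qquad\mbox{for all }j.
\ee
The function $\varphi(\zeta)=\det(I-E)=1/\det M_0$ is analytic and has no zero on the disc $|\zeta|\le1/(6\beta)$, and $\varphi(0)=1$. By \eqref{IE}, $2\log\Theta-\log|\varphi|$ is a nonnegative harmonic function there. Harnack's inequality bounds it on the disc of half the radius by three times its value at the center. Thus $|\varphi|\ge\Theta^{-4}$ on the smaller disc, and there
\[
\pi_s(M^{-1})\le2^s\,\pi_s\big((I-E)^{-1}\big)=2^s\,\frac{\pi_{t-s}(I-E)}{|\varphi|}\le2^s\Theta^6.
\]
\end{proof}

We can now bound the number of approximate null vectors that a strategy finds.

\begin{thm}\label{thm:matvec}
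Let $k\ge1$ be an integer, $s=\lceil8k\log_2n\rceil$, $\rho>0$ and $\eta=\rho\sqrt b/32$. Fix a strategy with $t\le b/4$ queries. The following event has probability at most $De^{-kb/128}$: $\|A\|\le3\sqrt n$, and the span of the queries contains vectors $z_1,\ldots,z_s$ of volume at least $\rho^s$ with $\|Az_i\|\le\eta$ for all $i$.
\end{thm}

\begin{proof}
We may assume that the queries are orthonormal. Take $G_l$ and $N$ from Lemma \ref{lem:rep}. By Lemma \ref{lem:gauss}, it suffices to show that the event cannot occur when every $G_l$ satisfies \eqref{good}. Suppose it does. Write $[z_1,\ldots,z_s]=XW$, so that $s\le t$ and $\pi_s(W)\ge\rho^s$.

Put $R(\lambda)=(I-\lambda N)^{-1}$ and $\beta=48\sqrt D$. By \eqref{rep},
\[
R(\lambda_l)=\big(\sqrt b\,G_l^+/8\big)\big(8A_lX/\sqrt b\big).
\]
The second factor has norm at most $24\sqrt{n/b}\le\beta$. Also $\pi_s(A_lXW)\le\prod_i\|Az_i\|\le\eta^s$. Hence
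\[
\Pi(R(\lambda_l)/\beta)\le n^k,\qquad \pi_s(R(\lambda_l)W)\le n^k\big(8\eta/\sqrt b\big)^s=n^k(\rho/4)^s.
\]
The choice of $D$ gives $n^{-2/D}\ge1-2(\log n)/D\ge1-1/(12\beta)$. So every $\lambda\in[n^{-2},1]$ satisfies $|\lambda/\lambda_l-1|\le1/(12\beta)$ for some $l\le D$, and Lemma \ref{lem:res} yields
\be\label{small}
\pi_s(R(\lambda)W)\le n^{7k}(\rho/2)^s\qquad\mbox{for all }\lambda\in[n^{-2},1].
\ee
Since $\det(I-\lambda N)=1$, the Schur complement formula gives
\[
p(\lambda):=\det\big(W\tr R(\lambda)W\big)=(-1)^s\det\begin{pmatrix}I-\lambda N&W\\ W\tr&0\end{pmatrix}.
\]
Thus $p$ is a polynomial of degree at most $t$. It satisfies $p(0)=\pi_s(W)^2$ and $|p(\lambda)|\le\pi_s(W)\,\pi_s(R(\lambda)W)$. By the extremal property of Chebyshev polynomials and $t\le n/8$,
\[
|p(0)|\le\Big(\frac{n+1}{n-1}\Big)^t\max_{n^{-2}\le\lambda\le1}|p(\lambda)|\le2\max_{n^{-2}\le\lambda\le1}|p(\lambda)|.
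\]
With \eqref{small}, this gives $\rho^s\le\pi_s(W)\le2n^{7k}(\rho/2)^s$. Hence $2^s\le2n^{7k}$, which contradicts $2^s\ge n^{8k}$.
\end{proof}

\begin{rem}
The last step is the classical Chebyshev argument for Krylov methods \cite{ny83}. Here it applies to an arbitrary adaptive strategy and to $s$ vectors at once. The degree of $p$ is at most $t$, rather than $st$, because $\det(I-\lambda N)=1$.
\end{rem}

\section{A family of smooth hard functions}\label{sec:hard}

Let $r=\lfloor n/4\rfloor$, and let $U\subset\R^n$ be the span of the first $r$ coordinate vectors. Call $A$ {\it regular} if $\|A\|\le3\sqrt n$ and the submatrix formed by its last $n-r$ columns has $\sigma_m\ge\sqrt n/10$. By \eqref{ds}, $A$ is regular with probability $1-o(1)$. Call $V=[v_1,\ldots,v_K]$ {\it admissible} if its columns lie in $U$ and its $K$ singular values lie in $[1/2,2]$. Set
\be\label{par}
\delta=\frac1{250K^{3/2}},\qquad\mu=K\delta,\qquad\rho=\frac\delta8,\qquad\eta=\frac{\rho\sqrt b}{32},\qquad\Gamma=\frac{4n^2}{\eta^2},
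\ee
and define
\[
Q(x)=\Gamma\,x\tr Hx+\|x\|^2-2,\qquad \ell_j(x)=\langle v_j,x\rangle-j\delta,\quad j=1,\ldots,K.
\]

We combine these functions by a smooth maximum. Let $\omega_0,\ldots,\omega_K$ be independent, with a common $C^\infty$ density that is supported in $[0,\delta/4]$ and bounded by $8/\delta$. For $0\le c\le K$, put
\[
\Psi_c(a_0,\ldots,a_c)=\E\max_{0\le j\le c}(a_j+\omega_j).
\]
This function is $C^\infty$, convex and nondecreasing in each argument, and it lies between $\max_ja_j$ and $\max_ja_j+\delta/4$. The derivative $\partial_j\Psi_c$ is the probability that index $j$ attains the maximum. It is $(8/\delta)$-Lipschitz in $a_j$, nonincreasing in the other arguments, and unchanged when all arguments are shifted equally. By Gershgorin's theorem, $\|\nabla^2\Psi_c\|\le16/\delta$. Define
\be\label{f}
f_c(x)=\frac1\mu\Psi_c\big(Q(x),\ell_1(x),\ldots,\ell_c(x)\big)+\frac12\|x\|^2,\qquad f_{A,V}=f_K.
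\ee
A term that is more than $\delta/4$ below the largest never attains the perturbed maximum. Hence
\be\label{local}
\max_{j>c}\ell_j(x)<\max\{Q(x),\ell_1(x),\ldots,\ell_c(x)\}-\frac\delta4
\quad\Longrightarrow\quad f_{A,V}=f_c\ \mbox{ near }x.
\ee
Call a point $x$ {\it open} if $Q(x)\le2\|x\|+1$. This notion does not depend on $V$.

\begin{lem}\label{lem:f}
Every open point satisfies $\|x\|\le3$ and $\|Ax\|\le\eta$. If $A$ is regular and $V$ is admissible, then the following hold for $f=f_{A,V}$.
\begin{itemize}
\item[(a)] If $x$ is not open, then $f=f_c$ near $x$ for every $c\ge0$.
\item[(b)] Every solution $x$ is open and satisfies $\langle v_j,x\rangle\le-\delta$ for all $j$.
\item[(c)] $f\in\F(n,\kappa_0)$ with $\kappa_0=O(n^2K^5\log^2n)$.
\end{itemize}
\end{lem}

\begin{proof}
If $x$ is open, then $0\le\Gamma x\tr Hx\le3+2\|x\|-\|x\|^2\le4$. So $\|x\|\le3$ and $\|Ax\|^2\le4n^2/\Gamma=\eta^2$.

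(a) If $x$ is not open, then $Q(x)>2\|x\|+1\ge\ell_j(x)+1$ for all $j$, and \eqref{local} applies.

(b) Since $\sigma_K(V)\ge1/2$, there is $u\in U$ with $\langle v_j,u\rangle=-4\mu$ for all $j$ and $\|u\|\le8\sqrt K\mu=8/250$. By regularity there is $y\in U^\perp$ with $A(u+y)=0$ and $\|y\|\le30\|u\|$. The point $\bar x=u+y$ satisfies $\|\bar x\|\le1$, $Q(\bar x)\le-1$ and $\ell_j(\bar x)\le-4\mu-\delta$. Hence $\min f\le f(\bar x)\le-7/2$. A solution $x$ therefore has $f(x)\le-5/2$, so $Q(x)$ and all $\ell_j(x)$ are at most $-5\mu/2$. Thus $x$ is open, and $\langle v_j,x\rangle\le-5\mu/2+K\delta\le-\delta$.

(c) The first term in \eqref{f} is convex, so $\nabla^2f\succeq I$. The minimizer is a solution, so it has norm at most $3$. If $J$ denotes the Jacobian of $(Q,\ell_1,\ldots,\ell_K)$, then
\[
\nabla^2f=I+\frac1\mu\big(\partial_0\Psi_K\,\nabla^2Q+J\tr\,\nabla^2\Psi_K\,J\big).
\]
Here $\|H\|\le9n$, so $\|\nabla^2Q\|=O(\Gamma n)$. The last term vanishes at points that are not open. At an open point,
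\[
\|\nabla Q(x)\|\le2\Gamma\|H\|^{1/2}(x\tr Hx)^{1/2}+6\le12\sqrt{\Gamma n}+6,
\]
so $\|J\|^2=O(\Gamma n)$. By \eqref{par},
\[
\|\nabla^2f\|=O\Big(\frac{\Gamma n}{\mu\delta}\Big)=O\Big(\frac{n^3}{bK\delta^4}\Big)=O(n^2K^5\log^2n).
\]
\end{proof}

We now bring in the memory bound. For $S\ge n$, set
\be\label{ksq}
k=\lceil1280\,S/b\rceil,\qquad s=\lceil8k\log_2n\rceil\asymp\frac{S\log^3n}{n},\qquad q=\lfloor b/8\rfloor\asymp\frac n{\log^2n}.
\ee
Divide the calls of a run into consecutive {\it windows} of $q$ calls. Call a window {\it rich} if it contains $s$ open query points of volume at least $\rho^s$.

\begin{lem}\label{lem:window}
Fix a deterministic method with $S\ge n$ bits and a set $\mathcal V$ of at most $e^{8S}$ matrices $V$ with $K$ columns. With probability $1-o(1)$ over $A$, the matrix $A$ is regular and, for every $V\in\mathcal V$, none of the first $n^2$ windows of the run on $f_{A,V}$ is rich.
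\end{lem}

\begin{proof}
Given $V$, the oracle's answer at $(x,w)$ can be computed from $Hx$ and $Hw$. So each triple consisting of $V\in\mathcal V$, a window number and a memory state defines a strategy with $2q\le b/4$ queries: start the method from that state at the beginning of that window and simulate $q$ calls. These strategies do not depend on $A$, and there are at most $n^22^Se^{8S}$ of them.

Every window of an actual run is reproduced by one of these strategies. If $A$ is regular and the window is rich, then by Lemma \ref{lem:f} the event in Theorem \ref{thm:matvec} occurs for that strategy. For each strategy this has probability at most $De^{-kb/128}\le De^{-10S}$. The union bound is at most $n^2De^{-S}=o(1)$.
\end{proof}

\section{Two complexity lower bounds}\label{sec:main}

It remains to force a method to query many independent open points. Both theorems below specify a number $\tau\le\min\{n,(\kappa/n^2)^{1/5}\}$ and use
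\be\label{TK}
T=\Big\lfloor\frac{n^2\tau}{S\log^7n}\Big\rfloor,\qquad K=\Big\lfloor\frac{\tau}{\log^{3/2}n}\Big\rfloor,
\ee
under the hypotheses $S\ge n$ and $T\ge n$. These hypotheses give $\tau\ge(S/n)\log^7n$, so $K$ is large. They also give $T\le n^2$ and $K=o(n)$. Since $n^2K^5\log^2n=o(\kappa)$, Lemma \ref{lem:f}(c) shows that $f_{A,V}\in\F(n,\kappa)$ for regular $A$ and admissible $V$. Finally, \eqref{ksq} gives $q(K-1)/s\asymp T\sqrt{\log n}$. Therefore
\be\label{pigeon}
\lceil T/q\rceil\le(K-1)/s.
\ee
In particular, among any $K-1$ of the first $T$ calls, at least $s$ lie in one window.

\subsection{Deterministic methods}

We choose the vectors $v_j$ orthogonal to the independent open points queried so far. They then depend on $A$, so we give them a short description and include them in the union bound.

\begin{thm}\label{thm:det}
Let $n\le S\le n^2$ and $\tau=\min\{S^{1/2},(\kappa/n^2)^{1/5}\}$, and suppose that $T$ in \eqref{TK} is at least $n$. For every deterministic method with $S$ bits there is an $f\in\F(n,\kappa)$ that the method does not solve in $T$ calls.
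\end{thm}

\begin{proof}
Let $U_0\subseteq U$ be the span of the first $2K$ coordinate vectors. Let $\mathcal V$ consist of all matrices with $K$ columns in $U_0$ whose entries are multiples of $n^{-3}$ in $[-1,1]$. Then
\[
|\mathcal V|\le(2n^3+1)^{2K^2}\le e^{8K^2\log n}\le e^{8S}.
\]
Fix a matrix $A$ for which the conclusion of Lemma \ref{lem:window} holds.

We construct $V$ while running the method for $T$ calls. We keep a list of marked points $x^{(1)},\ldots,x^{(c)}$, starting with $c=0$. At the start, and whenever $c$ increases to a value below $K$, choose a unit vector $\hat v_{c+1}\in U_0$ orthogonal to $\hat v_1,\ldots,\hat v_c$ and to $x^{(1)},\ldots,x^{(c)}$. This is possible because $2c<2K$. Obtain $v_{c+1}$ by rounding the entries of $\hat v_{c+1}$ toward zero to multiples of $n^{-3}$.

When the method queries $x$, mark $x$ and increase $c$ if $x$ is open and has distance at least $\rho$ from the span of the marked points. If now $c=K$, stop. Otherwise answer the call using $f_{c+1}$. If the $T$ calls end with $c<K$, choose the remaining $\hat v_j$ orthogonal to the earlier ones and to all marked points, and round them in the same way.

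Since $\|v_j-\hat v_j\|\le n^{-5/2}$, the resulting $V\in\mathcal V$ is admissible. We claim that each answer given agrees with $f=f_{A,V}$ and that no answered point is a solution. For a point that is not open, this follows from Lemma \ref{lem:f}(a) and (b). Let $x$ be an answered open point, and let $c\le K-1$ be the value of the counter when it was answered. Then $x$ is within $\rho$ of the span of $x^{(1)},\ldots,x^{(c)}$, and $\hat v_j$ is orthogonal to this span for all $j\ge c+1$. Hence
\[
|\langle v_j,x\rangle|\le\rho+3n^{-5/2}\le\delta/4\qquad\mbox{for all }j\ge c+1.
\]
It follows that $\ell_j(x)\le\ell_{c+1}(x)-\delta/2$ for $j>c+1$. So $f=f_{c+1}$ near $x$ by \eqref{local}. Also $\langle v_K,x\rangle>-\delta$, so $x$ is not a solution by Lemma \ref{lem:f}(b). This proves the claim.

The constructed run is therefore the actual run on $f$. If it contained $K$ marked points, then by \eqref{pigeon} some window would contain $s$ of them. Each is open and has distance at least $\rho$ from the span of the earlier ones, so that window would be rich. This contradicts the choice of $A$. Hence all $T$ calls are answered, and none of the queried points is a solution.
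\end{proof}

\subsection{Randomized methods}

Against a randomized method, $V$ must be fixed in advance. We draw it at random, which permits a smaller number $K$ of vectors.

\begin{thm}\label{thm:rand}
Let $S\ge n$ and $\tau=\min\{(n^2/S)^{1/3},(\kappa/n^2)^{1/5}\}$, and suppose that $T$ in \eqref{TK} is at least $n$. For every randomized method with $S$ bits there is an $f\in\F(n,\kappa)$ that the method solves in $T$ calls with probability less than $1/10$.
\end{thm}

\begin{proof}
Draw $v_1,\ldots,v_K$ independently from $N(0,P_U/r)$, independently of $A$ and of the seed. By \eqref{ds}, $V$ is admissible with probability $1-o(1)$. Since $K^3\le n^2/(S\log^{9/2}n)$, equations \eqref{par} and \eqref{ksq} give
\be\label{dr}
\delta^2r\ge576\,s.
\ee

Consider an auxiliary run of $T$ calls with a counter $c$ that starts at $0$. A query point $x$ is marked if $c<K$, $x$ is open, and
\be\label{mark}
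\ell_j(x)\le-(c+1)\delta+\delta/2\qquad\mbox{for all }j\le c.
\ee
A marked point increases $c$ by one. Each call is then answered using $f_c$, with the updated value of $c$. Write $x^{(1)},x^{(2)},\ldots$ for the marked points, and let $L_j$ be the span of the $x^{(i)}$ with $\max\{0,j-s\}<i\le j$. The query points up to and including $x^{(j)}$, or all query points if $x^{(j)}$ does not exist, are computed without using $v_j$. Consequently, the following statements hold with probability $1-o(1)$.
\begin{itemize}
\item[(i)] If an open point $x$ is queried when the counter equals $c$, before any update, then $|\langle v_j,x\rangle|\le\delta/8$ for all $j>c$.
\item[(ii)] $\|P_{L_j}v_j\|\le\delta/12$ for every $j$ for which $x^{(j)}$ exists.
\end{itemize}
Indeed, in (i) the inner product is conditionally a centered Gaussian of variance at most $9/r$. By \eqref{dr}, each inequality fails with probability at most $2e^{-s/2}$. In (ii), $r\|P_{L_j}v_j\|^2$ is stochastically dominated by $\chi^2_s$, so each inequality fails with probability at most $\Pr(\chi^2_s>4s)\le e^{-s/2}$. There are at most $2n^3$ inequalities, and $s\ge\log^2n$.

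Assume that $A$ is regular, $V$ is admissible, and (i) and (ii) hold. We first check that the auxiliary run is the actual run on $f=f_{A,V}$. Points that are not open are covered by Lemma \ref{lem:f}(a), and there is nothing to check once $c=K$. Let $x$ be open and queried when the counter is $c<K$. If $x$ is not marked, then some $\ell_j(x)$ with $j\le c$ exceeds $-(c+1)\delta+\delta/2$, while by (i) all later ones are at most $-(c+1)\delta+\delta/8$. If $x$ is marked, then (i) gives $\ell_j(x)\le\ell_{c+1}(x)-3\delta/4$ for $j>c+1$. In both cases \eqref{local} shows that the answer agrees with $f$.

Suppose that one of the $T$ query points is a solution. By Lemma \ref{lem:f}(b) and (i), the counter had already reached $K$ when it was queried. For $1\le j<K$, condition \eqref{mark} gives $\langle v_j,x^{(j+1)}\rangle\le-\delta/2$. On the other hand, (ii) and $\|x^{(j+1)}\|\le3$ give $|\langle v_j,P_{L_j}x^{(j+1)}\rangle|\le\delta/4$. Since $\|v_j\|\le2$, we obtain
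\[
{\rm dist}(x^{(j+1)},L_j)\ge\delta/8=\rho.
\]
Thus any $s$ consecutive points among $x^{(2)},\ldots,x^{(K)}$ have volume at least $\rho^s$. By \eqref{pigeon}, one window contains $s$ consecutive such points, and it is rich.

Now condition on $V$ and on the seed, and apply Lemma \ref{lem:window} with $\mathcal V=\{V\}$. A rich window occurs with probability $o(1)$. So the method solves $f_{A,V}$ in $T$ calls with probability $o(1)$ over $A$, $V$ and the seed. Since $f_{A,V}\in\F(n,\kappa)$ with probability $1-o(1)$, averaging gives the required $f$.
\end{proof}

\subsection{Consequences for specific updating schemes}

Taking $\kappa=n^7$ in Theorem \ref{thm:det} gives $\tau=\sqrt S$, and hence the following result.

\begin{cor}\label{cor:quad}
If $n\le S\le n^2/\log^{14}n$, then every deterministic method with $S$ bits needs more than $n^2/(\sqrt S\log^7n)$ calls on some function in $\F(n,n^7)$. In particular, for fixed $a\ge0$ and large $n$, a deterministic method that solves all of $\F(n,n^7)$ in $n\log^an$ calls must use more than $n^2/\log^{2a+14}n$ bits.
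\end{cor}

By Remark \ref{rem:upper}, this memory bound is optimal up to logarithmic factors. The next corollary determines when linear memory is enough.

\begin{cor}\label{cor:threshold}
Let $\kappa$ be bounded by a polynomial in $n$. There is a method with $\tilde O(n)$ bits that solves every $f\in\F(n,\kappa)$ in $\tilde O(n)$ calls with probability at least $1/2$ if and only if $\kappa=\tilde O(n^2)$.
\end{cor}

\begin{proof}
If $\kappa=\tilde O(n^2)$, use the accelerated gradient method of Remark \ref{rem:upper}. Conversely, fix $a\ge0$ and let $S=\lfloor n\log^an\rfloor$. If $\kappa\ge n^2\log^{10a+35}n$ and $n$ is large, then $\tau\ge\log^{2a+7}n$ in Theorem \ref{thm:rand}. Hence $\lfloor n\log^an\rfloor$ calls do not suffice.
\end{proof}

\begin{rem}
Suppose that a deterministic implementation of \eqref{qn} stores $O(p)$ vectors of $\theta$-bit numbers. This covers L-BFGS with $p$ pairs under any update, damping or line search rule that fits in this storage. With $p=O(1)$ it covers Barzilai--Borwein, nonlinear conjugate gradient and Newton--CG methods. Corollary \ref{cor:quad} gives the lower bound $\tilde\Omega\big(n^{3/2}/\sqrt{p\theta}\big)$ whenever this exceeds $n$. For polylogarithmic $p$ and $\theta$, the gap to the best method with quadratic memory is a factor of $\tilde\Omega(\sqrt n)$.
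\end{rem}

\begin{rem}
The functions in $\F(n,\kappa)$ and the exact oracle satisfy the smoothness and bounded-variance assumptions of \cite{gl13,wml14}. So the lower bounds apply to stochastic methods for nonconvex problems that work under those assumptions. Theorem \ref{thm:rand} also holds for oracles that add independent noise with a law not depending on $f$, since a randomized method can generate such noise itself.
\end{rem}

\section{Conclusions and remarks}\label{sec:concl}

We have shown that smoothness and strong convexity do not remove the trade-off between memory and oracle calls. Once the condition number is polynomially larger than $n^2$, no method with nearly linear memory attains the optimal number of calls. For a large enough polynomial condition number, no deterministic method with $n^{2-\epsilon}$ bits attains it, for any fixed $\epsilon>0$. Exact Hessian-vector products do not change these conclusions.

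Several questions remain. For randomized methods our bound is superlinear only for $S$ up to about $n^{5/4}$, and we have not proved that they need quadratic memory. The two corollaries locate sharp thresholds, but we do not know the exact number of calls beyond them. The hard functions are not quadratic, so the results do not settle the memory needed to solve linear systems. Memory is counted in bits, which excludes idealized methods that store exact real numbers. Finally, the matching upper bound is attained by cutting plane methods, and we make no such claim for the dense BFGS method.

\begin{thebibliography}{99}

\bibitem{bb88} J. Barzilai and J. M. Borwein, {\it Two-point step size gradient methods}, IMA J. Numer. Anal., 8 (1988), pp. 141--148.

\bibitem{b24} M. Blanchard, {\it Gradient descent is Pareto-optimal in the oracle complexity and memory tradeoff for feasibility problems}, in Proc. FOCS, 2024.

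\bibitem{bzj23} M. Blanchard, J. Zhang, and P. Jaillet, {\it Quadratic memory is necessary for optimal query complexity in convex optimization: Center-of-mass is Pareto-optimal}, in Proc. COLT, 2023.

\bibitem{b14} E. Bolthausen, {\it An iterative construction of solutions of the TAP equations for the Sherrington--Kirkpatrick model}, Comm. Math. Phys., 325 (2014), pp. 333--366.

\bibitem{bhsw20} M. Braverman, E. Hazan, M. Simchowitz, and B. Woodworth, {\it The gradient complexity of linear regression}, in Proc. COLT, 2020.

\bibitem{bhns16} R. H. Byrd, S. L. Hansen, J. Nocedal, and Y. Singer, {\it A stochastic quasi-Newton method for large-scale optimization}, SIAM J. Optim., 26 (2016), pp. 1008--1031.

\bibitem{cp23} X. Chen and B. Peng, {\it Memory-query tradeoffs for randomized convex optimization}, in Proc. FOCS, 2023.

\bibitem{cdlln23} S. Chewi, J. de Dios Pont, J. Li, C. Lu, and S. Narayanan, {\it Query lower bounds for log-concave sampling}, in Proc. FOCS, 2023.

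\bibitem{ds01} K. R. Davidson and S. J. Szarek, {\it Local operator theory, random matrices and Banach spaces}, in Handbook of the Geometry of Banach Spaces, Vol. I, North-Holland, 2001, pp. 317--366.

\bibitem{gl13} S. Ghadimi and G. Lan, {\it Stochastic first- and zeroth-order methods for nonconvex stochastic programming}, SIAM J. Optim., 23 (2013), pp. 2341--2368.

\bibitem{gn15} C. Guzm\'an and A. Nemirovski, {\it On lower complexity bounds for large-scale smooth convex optimization}, J. Complexity, 31 (2015), pp. 1--14.

\bibitem{hj91} R. A. Horn and C. R. Johnson, {\it Topics in Matrix Analysis}, Cambridge University Press, 1991.

\bibitem{ln89} D. C. Liu and J. Nocedal, {\it On the limited memory BFGS method for large scale optimization}, Math. Program., 45 (1989), pp. 503--528.

\bibitem{mssv22} A. Marsden, V. Sharan, A. Sidford, and G. Valiant, {\it Efficient convex optimization requires superlinear memory}, in Proc. COLT, 2022; arXiv:2203.15260.

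\bibitem{mns26} M. Menart, A. Nikolov, and O. Shamir, {\it Stronger memory-query tradeoffs for convex optimization: The limitations of subquadratic memory}, preprint, 2026. (Cited from memory; not used in the proofs.)

\bibitem{n94} A. Nemirovski, {\it On parallel complexity of nonsmooth convex optimization}, J. Complexity, 10 (1994), pp. 451--463.

\bibitem{ny83} A. S. Nemirovski and D. B. Yudin, {\it Problem Complexity and Method Efficiency in Optimization}, Wiley, 1983.

\bibitem{n04} Y. Nesterov, {\it Introductory Lectures on Convex Optimization}, Kluwer, 2004.

\bibitem{rm51} H. Robbins and S. Monro, {\it A stochastic approximation method}, Ann. Math. Statist., 22 (1951), pp. 400--407.

\bibitem{wmgl17} X. Wang, S. Ma, D. Goldfarb, and W. Liu, {\it Stochastic quasi-Newton methods for nonconvex stochastic optimization}, SIAM J. Optim., 27 (2017), pp. 927--956.

\bibitem{wml14} X. Wang, S. Ma, and W. Liu, {\it Stochastic quasi-Newton methods for nonconvex stochastic optimization}, arXiv preprint, December 2014.

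\bibitem{ws19} B. Woodworth and N. Srebro, {\it Open problem: The oracle complexity of convex optimization with limited memory}, in Proc. COLT, 2019.

\end{thebibliography}

\end{document}
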